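# Partition function identities and the screening of holes in matchings of the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give each matching of the square lattice the weight $z^{\text{number of holes}}$. We prove that the correlation length of this monomer–dimer model has exact order $z^{-4/7}$ as $z\to0$. On this scale the holes converge to a two-dimensional Coulomb gas, which we show to have exponentially decaying correlations. The results follow from identities that compare the model with two weakly coupled critical Ising lattices.

## 1. Introduction

Let $G$ be a finite piece of the square lattice, for instance an Aztec rectangle. Write $\operatorname{pm}(G\setminus H)$ for the number of perfect matchings after a set $H$ of vertices, the *holes*, has been deleted. For an Aztec rectangle, Ciucu [6] found this number when the holes lie on the symmetry axis, and Krattenthaler [21] when they lie on a line parallel to it. Such formulas lead to a law of interaction: finitely many distant holes behave like planar electric charges, with signs given by their colours [7]. For two holes of opposite colours at distance $r$ this is the $r^{-1/2}$ law of Fisher and Stephenson [14], proved in all directions by Dubédat [9].

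We ask what becomes of this law when holes may appear anywhere and in any number. Thus we consider
$$Z(G)=\sum_H z^{|H|}\operatorname{pm}(G\setminus H),\qquad z>0,\tag{1.1}$$
the partition function of the monomer–dimer model. Its evaluation is $\#P$-hard for planar graphs [20], and no solution is known for the square lattice. There is a unique Gibbs measure $\mathbb P$ on $\mathbb Z^2$ (see [19, 3]). Let $n_x$ be the indicator of a hole at $x$, and put
$$\rho=\mathbb E\,n_0,\qquad \Gamma(x)=\operatorname{Cov}(n_0,n_x),\qquad m(z)=-\limsup_{|x|\to\infty}\frac{\log|\Gamma(x)|}{|x|},$$
where $|x|$ is the maximum norm.

By the $r^{-1/2}$ law, pairs of holes in a square of side $r$ have total weight about $z^2r^{7/2}$. One therefore expects the holes to screen each other beyond the distance
$$\xi=z^{-4/7}.$$
This agrees with Gaunt's series analysis [16]. The best lower bound for $m(z)$ known to us, however, has order $z$ (see [2, 24]).

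We prove that $m(z)$ lies between two constant multiples of $z^{4/7}$ (Theorem 13). The lower bound on the rate holds for all observables (Theorem 11), and for the influence of the boundary of an arbitrary region, such as a holey Aztec rectangle (Theorem 12). The corresponding result for the critical Ising model in a magnetic field is due to Camia, Jiang and Newman [4].

We also show that the rescaled holes converge to the two-component Coulomb gas with pair weights $r^{\pm1/2}$ in the whole plane, and that this gas exhibits Debye screening (Theorem 14). It corresponds to the sine-Gordon model at coupling $\pi$. The closest earlier results concern small coupling [25] and the free fermion coupling $4\pi$ [1].

The main step is an exact identity (Theorem 5). On a torus, (1.1) equals a partition function of two coupled Ising lattices, times the mean of a phase. The phase is negligible as long as the torus is much smaller than $1/z$, which leaves ample room above $\xi$. On one torus of intermediate size we verify a criterion that involves only partition functions, and this criterion forces a spectral gap on arbitrarily large tori.

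Several ingredients come from the literature. Recolouring the paths of a superposition, the tool behind the Schur function identities of [21], appears here in the forms of [19, 3, 8]. The passage from perfect matchings to square ice is from [13]. The passage from there to two *independent* Ising models is classical, see [10]. The field theory of two coupled Ising planes was identified in [22], and chains of touching clusters are used in [4]. We also claim no originality for the doubling criterion, Lemma 3. We recall an argument of this kind from recent work on $O(N)$ models (cf. [23]), although we have not verified this attribution.

Section 2 collects auxiliary results. Section 3 contains the identities and the estimate for the phase. In Section 4 we study the coupled Ising lattices, and in Section 5 we state and prove the screening results. Throughout, $z$ is smaller than a suitable absolute constant, and $c,C$ are positive constants that do not depend on $z$. Integer parts are omitted where they do not matter.

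## 2. Four auxiliary lemmas

We allow a separate weight $z_v\ge0$ for a hole at $v$, always with $Z(G)>0$. All graphs are bipartite, with colours $\varepsilon_v=\pm1$. For a self-avoiding path $\gamma$, put $w_\gamma=Z(G\setminus\gamma)/Z(G)$.

The symmetric difference of two matchings consists of paths and cycles, which we call *components*. To *recolour* a component is to exchange the two matchings along it.

**Lemma 1.** *Consider two independent random matchings of a finite graph $G$.*

(i) *For $u\ne v$,*
$$-\varepsilon_u\varepsilon_v\operatorname{Cov}(n_u,n_v)=\tfrac12\Pr(u,v\text{ are the ends of one component})=z_uz_v\sum_{\gamma:u\to v}w_\gamma^2.\tag{2.1}$$
*In particular, $\sum_{v\neq u}|\operatorname{Cov}(n_u,n_v)|=\operatorname{Var}n_u$.*

(ii) *If $\widetilde G$ is a double cover of $G$, then $Z(\widetilde G)/Z(G)^2$ is the probability that every cycle component lifts to two disjoint cycles.*

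*Proof.* (i) The covariance is $\frac12\mathbb E(n_u-n_u')(n_v-n_v')$, and $n_u\ne n'_u$ exactly when $u$ is an end of a component. Recolouring this component cancels all contributions except those in which its other end is $v$. These have sign $-\varepsilon_u\varepsilon_v$. A given path $\gamma$ from $u$ to $v$ is a component with probability $2z_uz_vw_\gamma^2$.

(ii) Project a matching of $\widetilde G$ to $G$. The result consists of isolated vertices, doubled edges, paths and even cycles. A doubled edge has one preimage and a path has two. A cycle has two preimages if it lifts to two cycles, and none otherwise. Now compare with the trivial cover. ∎

**Lemma 2.** *Let $G$ and $G'$ both coincide with the square lattice within distance $R+1$ of $v$, and let all their weights there lie in $[\zeta,1]$. For independent random matchings of $G$ and $G'$, the probability that the symmetric difference contains a path from $v$ to distance $R$ is at most*
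$$50\,\zeta^{-4}\Big(\sum_{|x-v|=R}|\operatorname{Cov}_{G'}(n_v,n_x)|\Big)^{1/2}.$$

*Proof.* For an induced subgraph $F$ and a vertex $u$ with $|u-v|\le R$,
$$Z(F)=z_uZ(F-u)+\sum_{x\sim u}Z(F-u-x)\le 5\zeta^{-1}Z(F-u).$$
Let $\gamma$ be a path from $v$, stopped on reaching distance $R$. In each of its two alternating colourings, each end is missed by one colour. Hence $\gamma$ alternates between the matchings with probability at most $50\zeta^{-2}w_\gamma w'_\gamma$. Sum over $\gamma$, and apply the Cauchy–Schwarz inequality and Lemma 1(i). ∎

Let $Z_{L,M}$ be (1.1) for the $L\times M$ torus, where $L,M\geq4$ are even. Then $Z_{L,M}=Z_{M,L}=\operatorname{tr}T_L^M$. The matrix $T_L$ is indexed by the subsets of an $L$-cycle. Its entry at $(S,S')$ is the partition function of the cycle with $S\cup S'$ deleted if $S\cap S'=\emptyset$, and is $0$ otherwise. It is symmetric and primitive. Put
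$$D(L,M)=2\log Z_{L,M}-\log Z_{L,2M},$$
$$\Delta(L)=4\log Z_{L,L}-\log Z_{2L,2L}=2D(L,L)+D(2L,L).\tag{2.2}$$

**Lemma 3.** *Suppose that $44\Delta(L)\le e^{-\mu L}$ for some $\mu>0$. Then, for every $L'=2^jL$, the eigenvalues of $T_{L'}$ other than the largest one, $\lambda_0$, have modulus at most $e^{-\mu}\lambda_0$.*

*Proof.* The numbers $p_i=\lambda_i^M/Z_{L,M}$ form a probability vector, and $e^{-D(L,M)}=\sum p_i^2\le p_0$. Thus $D\ge0$. If $D=D(L,M)\le\frac12$, then
$$\frac{1-p_0}{p_0}\le e^D-1\le\sqrt2\,D,\qquad D(L,2M)\le2\log\Big(1+\frac{(1-p_0)^2}{p_0^2}\Big)\le4D^2.\tag{2.3}$$
Write $\Delta=\Delta(L)$. By (2.3), $D(2L,2L)\le4\Delta^2$. The symmetry of $Z_{L,M}$ gives
$$D(4L,L)=2D(2L,L)-2D(L,2L)+D(2L,2L)\le3\Delta.$$
Hence $D(4L,2L)\le36\Delta^2$, and so $\Delta(2L)\le44\Delta^2$. By induction, $44\Delta(L')\le e^{-\mu L'}$. The first part of (2.3), for the $L'\times L'$ torus, finishes the proof. ∎

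The last lemma is quoted. It concerns the random-cluster model with $q=2$, or *FK model*, at its critical point $p=2-\sqrt2$ on the square lattice. Part (i) is from [5] and [12, Theorem 1.2]. Part (ii) is the one-arm estimate of [11], together with quasi-multiplicativity [5]. We also use the FKG and Holley inequalities, the domain Markov property and self-duality [17].

**Lemma 4.** *The following hold uniformly in the boundary conditions.*

(i) *For every $\lambda>0$ there is $c>0$ with this property. In a domain bounded by a simple lattice loop, two disjoint boundary arcs are joined by an open path with probability at least $c$ if their extremal distance is at most $\lambda$. They are joined with probability at most $1-c$ if their extremal distance is at least $1/\lambda$.*

(ii) *A square annulus with radii $1\le r<R$ is crossed with probability between $c(r/R)^{1/8}$ and $C(r/R)^{1/8}$.*

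Say that a vertex has an *$r$-arm* if it is connected to distance $r$. Part (ii), applied to disjoint annuli, gives
$$\Pr(v\text{ has an }r\text{-arm})\asymp r^{-1/8},\qquad \Pr(u,v\text{ have }r\text{-arms})\le Cr^{-1/8}(1+|u-v|)^{-1/8}\tag{2.4}$$
for $|u-v|=O(r)$.

An *$r$-net* in a region is a connected open set that meets every path of diameter at least $r$ in the region. By part (i) and the FKG inequality, a rectangle or square annulus whose dimensions are fixed multiples of $r$ contains an $r$-net with probability at least $c$.

## 3. Partition function identities

Colour the faces of the $L\times M$ torus like a chessboard, and call those of one colour *cells*. Each edge belongs to one cell, and each vertex to two. Define
$$\beta=2^{1/4},\qquad t=\sqrt2-1,\qquad \tan\theta=\frac z{2\beta},\qquad y=\sin\theta,$$
so that $\theta\asymp y\asymp z$. We introduce two further models.

The first is a matching model. Split each vertex $v$ into two vertices $v',v''$, one for each of its cells, and join both to a new vertex $v^\circ$. We call these three vertices the *triple* of $v$. Holes at $v'$ and $v''$ have weight $a=\beta\tan(\theta/2)$, and a hole at $v^\circ$ has weight $b=\beta^{-1}\tan\theta$. Let $\widehat Z_{L,M}$ be the partition function of this *split graph*, and let $\widehat{\mathbb E}$ be the expectation.

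The second is a spin model. Place a spin $\pm1$ at each corner of each cell. A cell with spins $\sigma_1,\dots,\sigma_4$ in cyclic order has weight
$$W(\sigma)=\mathbf 1[\sigma_1\sigma_2\sigma_3\sigma_4=1]\;t^{\mathbf 1[\sigma_1\ne\sigma_2]+\mathbf 1[\sigma_2\ne\sigma_3]}.$$
A vertex $v$ carries two spins. Let $Y_v$ be their mean, and let $d_v$ be the indicator that they differ. The vertex has weight $y^{d_v}$. Write $\langle\cdot\rangle$ for the resulting expectation, and put
$$\Phi=\theta\sum_v\varepsilon_vY_v,\qquad h_v=d_v+i\varepsilon_v\,y\cos\theta\,Y_v+y^2Y_v^2 .$$

**Theorem 5.** *For every set $U$ of vertices of the torus,*
$$Z_{L,M}\;\mathbb E_{L,M}\prod_{v\in U}n_v=\widehat Z_{L,M}\,\Big\langle e^{i\Phi}\prod_{v\in U}h_v\Big\rangle.\tag{3.1}$$
*For $u\neq v$ and two independent matchings of the split graph, let $J_{uv}$ be the number of components with one end in the triple of $u$ and the other in the triple of $v$. Then*
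$$\big|\langle d_ud_v\rangle-\langle d_u\rangle\langle d_v\rangle\big|\le\tfrac12\widehat{\mathbb E}J_{uv}=y^2\langle Y_uY_v\rangle.\tag{3.2}$$

*Proof.* For a cell, let $k_j\in\{0,1\}$ record whether its $j$-th corner is covered by an edge of that cell. The number $P(k)$ of ways to achieve this is $1$ for no corner, $1$ for two adjacent corners, $2$ for all four corners, and $0$ otherwise. We claim that
$$P(k)=\frac1{8t}\sum_\sigma W(\sigma)\prod_{j=1}^4\beta^{k_j}e^{i\pi e_j\sigma_j/4},\qquad e_j=\varepsilon_j(1-2k_j).\tag{3.3}$$
If $\sum k_j$ is odd, then $\sum e_j\sigma_j=\pm2$, and the terms of $\sigma$ and $-\sigma$ cancel. If $\sum k_j$ is even, the product of the exponentials is $-1$ for $\sigma=\pm e$ and $1$ otherwise. Since $\sum W=4$, the right-hand side then equals $\beta^{\sum k_j}(1-W(e))/(2t)$. Here $W(e)$ is $t^2$ for no corner or all corners, $t$ for two adjacent corners, and $1$ for two opposite corners. As $1-t^2=\sqrt2(1-t)=2t$, this proves (3.3).

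Both partition functions are sums over the $k$'s, with a factor $P$ for each cell and a symmetric factor $A_{kk'}$ for each vertex. Insert (3.3) and sum over the $k$'s. A vertex $v$ with spins $\sigma,\sigma'$ receives the factor
$$\begin{cases}2\beta A_{01}+i\varepsilon_v\sigma\,(A_{00}-\beta^2A_{11})&\text{if }\sigma=\sigma',\\ A_{00}+\beta^2A_{11}&\text{if }\sigma\ne\sigma'.\end{cases}\tag{3.4}$$
For the torus, $(A_{00},A_{01},A_{11})=(z,1,0)$, and (3.4) equals
$$\frac{2\beta}{\cos\theta}\,y^{d_v}e^{i\theta\varepsilon_vY_v}.$$
For the split graph,
$$(A_{00},A_{01},A_{11})=(2a+a^2b,\ 1+ab,\ b)=(\beta\tan\theta,\ 1/\cos\theta,\ \beta^{-1}\tan\theta),$$
and (3.4) equals the same expression without the phase. Prescribing a hole at $v$ replaces $(z,1,0)$ by $(z,0,0)$, which multiplies (3.4) by $h_v$. This proves (3.1).

In the split graph, let
$$Q_v=\varepsilon_v(n_{v'}+n_{v''}-n_{v^\circ})=\varepsilon_v(1-k-k')$$
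be the sum of the colours of the holes in the triple of $v$. By (3.4), inserting $Q_v$ amounts to inserting $iyY_v$, and inserting $Q_v^2$ amounts to inserting $d_v$. Thus $\operatorname{Cov}(Q_u,Q_v)=-y^2\langle Y_uY_v\rangle$, and the equality in (3.2) follows from (2.1).

For the inequality, express $\operatorname{Cov}(Q_u^2,Q_v^2)$ by two independent matchings, and recolour all components with an end in the triple of $u$. This cancels the contribution of the event $J_{uv}=0$. ∎

The signs $\varepsilon_v$ make $\Phi$ a sum of gradients. We can therefore bound it by the method of Fröhlich, Simon and Spencer [15].

**Theorem 6.** *For real $\lambda$ we have $\langle e^{\lambda\Phi}\rangle\le e^{\lambda^2\theta^2LM}$. Consequently,*
$$1-\theta^2LM\le Z_{L,M}/\widehat Z_{L,M}\le1.\tag{3.5}$$

*Proof.* For a lattice edge $e=uv$, let $\nabla_e=\varepsilon_u\sigma_u+\varepsilon_v\sigma_v$, where the spins are those of the cell containing $e$. With $e^{-8\kappa}=t$,
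$$W=\tfrac12(1+\sigma_1\sigma_2\sigma_3\sigma_4)\prod_{e}e^{-\kappa\nabla_e^2}.$$
Fix a real number $\alpha$. For a function $g$ on the edges with values in $\{0,\pm\alpha\}$, let $\Xi(g)$ be the spin partition function with each $\nabla_e$ replaced by $\nabla_e-g_e$.

Cut the torus into halves along two opposite horizontal or vertical lines through face centres. The corresponding reflection maps cells to cells. The halves interact through two kinds of factors:

- factors $1+(\sigma_1\sigma_2)(\sigma_3\sigma_4)$, in which the two products are mirror images;
- factors $e^{-\kappa(\sigma-\sigma'-g_e)^2}$, which are Gaussian averages over $s$ of $e^{is\sigma}e^{-is\sigma'}e^{-isg_e}$.

The Cauchy–Schwarz inequality therefore gives $\Xi(g)^2\le\Xi(g^+)\Xi(g^-)$. Here $g^\pm$ is obtained by reflecting one half of $g$, with a change of sign, and it vanishes on the cut edges.

Take a maximizer $g$ with as many zeros as possible. Then $g^+$ and $g^-$ are maximizers too. If $g$ were nonzero on a cut edge, one of them would have more zeros than $g$. Every edge is cut by some reflection, so $g=0$.

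Now take $g=\alpha$ on horizontal edges and $g=0$ on vertical ones. The horizontal $\nabla_e$ sum to $2\Phi/\theta$. Hence $\Xi(g)\le\Xi(0)$ reads
$$\langle e^{4\kappa\alpha\Phi/\theta}\rangle\le e^{\kappa\alpha^2LM}.$$
Since $16\kappa>1$, the first assertion follows. It implies $\langle\Phi^2\rangle\le2\theta^2LM$. By (3.1), the ratio in (3.5) is $\langle\cos\Phi\rangle$. ∎

## 4. Two coupled Ising lattices

Form a graph $\mathcal B$ on the centres of the faces that are not cells. Join two of them by a *long edge* if they lie on opposite sides of a cell, and by a *rung* if they share a lattice vertex. The long edges form two square lattices, the *layers*. The rungs join one layer to the other.

The edges of $\mathcal B$ cut the torus into triangles, one for each spin. The edges separating unequal spins form an even subgraph of $\mathcal B$ that is null-homologous modulo $2$. Each such subgraph arises from two spin configurations. Its weight is $\prod x_e$, where $x_e=t$ for long edges and $x_e=y$ for rungs.

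By [18], an even subgraph with law proportional to $\prod x_e$ is obtained as follows. Sample the FK configuration $\omega$ on $\mathcal B$ with $p_e=2x_e/(1+x_e)$, and take a uniform even subgraph of $\omega$. For long edges $p_e=2-\sqrt2$, so both layers are critical.

By Holley's inequality, the restriction of $\omega$ to a planar box dominates the following *product measure*. The layers are independent critical FK models with free boundary conditions, and each rung is open independently with probability $y$. The same holds for two disjoint boxes, with independent product measures.

In the next three lemmas we work with this product measure, but allow arbitrary boundary conditions in each layer. We identify the first layer with $\mathbb Z^2$, write $v^*=v+(\frac12,\frac12)$, and let $\Lambda_r(x)$ be the box of radius $r$ about $x$.

**Lemma 7.** *For each $\epsilon>0$ there are $k$ and $\eta>0$ with the following property. Let $R=[0,r]\times[-3r,3r]$ and $R'=[0,r]\times[-4r,4r]$. In one layer, under any boundary conditions on $R'$, the following hold with probability at least $1-\epsilon$.*

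(i) *There are at most $4k$ edge-disjoint open left–right crossings of $R$.*

(ii) *The crossings belong to at most $k$ clusters of $R'$, each with at least $\eta r^{15/8}$ vertices.*

*Proof.* We may assume that $r$ is large. Let $\gamma_1$ be the lowest crossing, and let $\gamma_{j+1}$ be the lowest crossing above $\gamma_j$ and disjoint from it. This is a largest family of vertex-disjoint crossings, and every crossing meets a member of it.

Condition on $\gamma_j$ and on the edges below it. Apply Lemma 4(i) to the part of $R'$ above $\gamma_j$, whose vertical sides have extremal distance at least $1/8$. It shows that $\gamma_{j+1}$ exists with probability at most $1-c$. So for large $k$ the family has at most $k$ members, with probability at least $1-\epsilon/2$. Menger's theorem then gives (i).

It remains to show that, under the same conditioning, the cluster of $\gamma_j$ is large with probability at least $1-\epsilon/(2k)$. Since $\gamma_j$ is open, the law of the edges above it dominates their law under the free measure on $R'$. We work with the latter.

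Let $x$ be a highest vertex of $\gamma_j$, say at distance $d\le r/2$ from the left side. Consider the scales $s=4^{-2}r,\dots,4^{-n}r$, omitting the one, if any, with $s<d<2s$. The set $\{v\in R':s\le|v-x|\le2s\}$ is a union of three or four rectangles of width $s$.

Call $s$ *successful* if these rectangles are all crossed lengthwise, and a crossing of the top one is connected inside it to $cs^{15/8}$ vertices. This has probability at least $c$, whatever happens at the other scales. Indeed, by (2.4) and the second moment method, with probability at least $c$ the middle of the top rectangle has $cs^{15/8}$ vertices with $(s/4)$-arms. The FKG inequality adds an $(s/4)$-net and the crossings.

At a successful scale, the union of the crossings is connected and separates $x$ from the right side, so it meets $\gamma_j$. The top rectangle lies above $\gamma_j$. Following the crossings from there until they first meet $\gamma_j$ uses only edges above $\gamma_j$. Thus the cluster of $\gamma_j$ has at least $c(4^{-n}r)^{15/8}$ vertices, with probability at least $1-(1-c)^{n-2}$. Take $n$ large. ∎

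Let $A(x,r)=\{v:r\le|v-x|\le5r\}$. Call $(x,r)$ *welded* if all open paths of the first layer that cross the ring $\{2r\le|v-x|\le3r\}$ are connected to each other inside $A(x,r)$. The connections may use both layers and the rungs.

**Lemma 8.** *There is $c_0>0$ such that, for $r\ge\xi$, there is an event $E(x,r)$ with the following properties under all boundary conditions on $A(x,r)$. It depends only on the first layer in $A(x,r)$, and it has probability at least $1-10^{-7}$. Given any first layer in $E(x,r)$, the pair $(x,r)$ is welded with probability at least $c_0$.*

*Proof.* A crossing of the ring crosses one of four $r\times6r$ rectangles in the short direction. Let $V$ be the set of first-layer vertices $v$ with $2r\le|v-x|\le4r$ that have an $(r/2)$-arm. Let $E(x,r)$ be the event that Lemma 7(ii) holds for the four rectangles and that
$$\sum_{u,v\in V}(1+|u-v|)^{-1/8}\le\eta^{-1}r^{29/8}.$$
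By (2.4) this sum has mean at most $Cr^{29/8}$. So suitable absolute constants $k,\eta$ give $E(x,r)$ the required probability.

Fix a first layer in $E(x,r)$, and let $S\subseteq V$ be one of the at most $4k$ clusters. Let $N$ count the $v\in S$ for which the rung $vv^*$ is open and $v^*$ has an $(r/2)$-arm in the second layer. By (2.4),
$$\mathbb EN\ge c\eta\,yr^{7/4},\qquad \mathbb EN^2\le\mathbb EN+C\eta^{-1}(yr^{7/4})^2.$$
As $yr^{7/4}\ge c$, we have $\Pr(N>0)\ge c$. By the FKG inequality, with probability at least $c_0$ this happens for every $S$ and the second layer contains an $(r/2)$-net in $A(x,r)$. All the clusters are then connected to the net. ∎

Call $x\in\ell\mathbb Z^2$ *good* if the following two conditions hold.

(a) The first layer has an open path of diameter at least $\delta\ell$ in $\Lambda_\ell(x)$.

(b) All such paths in $\Lambda_{2\ell}(x)$ are connected to each other in $\Lambda_{3\ell}(x)$, using both layers and the rungs.

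**Lemma 9.** *For each $\epsilon>0$ there are $\delta>0$ and $\ell\le C(\epsilon)\xi$ such that $x$ is good with probability at least $1-\epsilon$, under all boundary conditions on $\Lambda_{4\ell}(x)$.*

*Proof.* Choose $\delta$ so small that (a) fails with probability at most $\epsilon/4$. This is possible by Lemma 4(i), applied to many disjoint squares.

A path of diameter at least $\delta\ell/2$ in $\Lambda_{2\ell+1}(x)$ crosses one of $C(\delta)$ fixed rectangles of the shape in Lemma 7. By that lemma and self-duality, there is $k$, independent of $\ell$, such that with probability at least $1-\epsilon/4$ the first layer has at most $k$ edge-disjoint open paths of this kind, and at most $k$ edge-disjoint dual-open ones. Assume that this holds.

Consider two first-layer clusters of $\Lambda_{2\ell}(x)$ of diameter at least $\delta\ell$. Let $f(v)$ be the least number of closed edges on a lattice path in the box from the first cluster to $v$. For each $j\ge0$ smaller than the value of $f$ on the second cluster, the edges from $\{f\le j\}$ to $\{f>j\}$ are closed and separate the clusters. These edge sets are disjoint. The dual of each contains a path of diameter at least $\delta\ell/2$. Hence $f\le k$ on the second cluster.

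There are at most $k$ such clusters. We can therefore connect all of them by opening at most $k^2$ closed edges, chosen as a function of the first layer. Call these edges *gaps*. We shall bypass them through the second layer.

Put $r_j=20^j\lceil\xi\rceil$ and $\ell=10r_n/\delta$, where $n$ is still to be chosen. Call the points of $r_0\mathbb Z^2\cap\Lambda_{2\ell+r_0}(x)$ *centres*. There are at most $C\delta^{-2}400^n$ of them. For a given centre $p$, the annuli $A(p,r_1),\dots,A(p,r_n)$ are disjoint. So at least half of the events $E(p,r_j)$ fail with probability at most $2^n10^{-7n/2}$. Thus, except with probability $C\delta^{-2}2^{-n}$, at least half of these events hold for *every* centre.

Fix such a first layer, and assign to each gap a nearest centre. Discard the scales $r_j$ for which two assigned centres have distance in $[r_j,10r_j]$. At most $k^4$ scales are discarded. By Lemma 8, each assigned centre $p$ has a remaining scale $r(p)$ at which it is welded, except with probability $k^2(1-c_0)^{n/2-k^4}$. Choose $n$ so that the last two error probabilities are at most $\epsilon/4$ each.

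We show that (b) now holds. Retain an assigned centre $p$ with the largest $r(p)$, delete those at distance less than $r(p)$ from it, and repeat with the rest. Two retained centres are further apart than ten times the larger of their scales. So the boxes $\Lambda_{3r(p)}(p)$ are disjoint and not adjacent. Every gap lies in the interior of some $\Lambda_{2r(p)}(p)$.

Each of our clusters has a vertex outside all the boxes $\Lambda_{3r(p)}(p)$. Join two such vertices by a path of open edges and gaps. A passage through $\Lambda_{3r(p)}(p)$ that uses a gap begins and ends with an open crossing of the ring. Since $(p,r(p))$ is welded, this passage can be replaced by an open path. ∎

We return to the spin model.

**Theorem 10.** *On the $L\times M$ torus, let $1\le r\le\min(L,M,|u-v|)$. Then*
$$\langle Y_uY_v\rangle\le C\min\big(r^{-1/2},\,e^{-cr/\xi}\big),\qquad\langle d_u\rangle\le Cz,\qquad\langle d_ud_v\rangle\le Cz^2.\tag{4.1}$$
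*If $L,M\ge C\xi$, then $\langle d_u\rangle\ge cz^{8/7}$.*

*Proof.* The null-homologous even subgraphs of $\omega$ form a subgroup of index at most $4$ in the group of all its even subgraphs. So the conditioning that defines the spin model has probability at least $1/4$. Each rung is open with conditional probability at most $2y$. This gives the last two bounds in (4.1).

The product of a spin at $u$ and a spin at $v$ is a character of the subgroup. Suppose that, in the box of radius $r/3$ about $u$ or about $v$, there is an open closed walk that winds once around the two triangles at its centre. Then the character is nontrivial, and its mean is zero. Hence $\langle Y_uY_v\rangle$ is at most four times the probability that there is no such walk. This event is decreasing, so we may bound it under the product measure.

If there is no such walk, each of the two layers has a dual crossing of an annulus in each of the two boxes. By Lemma 4(ii) this has probability at most $C(r^{-1/8})^4$.

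For the exponential bound, take $\epsilon$ small in Lemma 9. We may assume $r\ge C\ell$. Any $N$ given sites of $\ell\mathbb Z^2$ are all bad with probability at most $\epsilon^{cN}$. Take an annulus about $u$ inside the box, with inner radius and width proportional to $r$. Counting paths of bad sites across it shows that it contains a circuit of good sites around $u$, except with probability $Ce^{-cr/\ell}$. The paths given by (a) at successive sites of this circuit are connected by (b). This produces the required walk.

Finally, suppose that $\omega$ has a contractible cycle through the rung at $u$. Then half of the subgroup contains this rung. So $\langle d_u\rangle$ is at least $1/8$ of the probability of such a cycle. Under the product measure in a box of radius $4\xi$, the following increasing events together produce one.

- The rung is open, and both its ends have $\xi$-arms in their layers. This has probability at least $cy\xi^{-1/4}$.
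- Both layers contain $\xi$-nets. This has probability at least $c$.
- Some other rung $vv^*$ within distance $\xi$ is open and has $\xi$-arms at both ends. By (2.4), the number of such rungs has mean of order $y\xi^{7/4}\asymp1$ and bounded second moment. So this has probability at least $c$.

The FKG inequality gives $\langle d_u\rangle\ge cy\xi^{-1/4}\ge cz^{8/7}$. ∎

## 5. The screening results

We begin with the spectral gap.

**Theorem 11.** *There is an absolute constant $c>0$ such that the following holds with $\mu=cz^{4/7}$. Let $f$ depend only on the edges meeting the half-plane $x_2\le0$, and let $g$ depend only on those meeting $x_2\ge r$, where $r\ge1$. Then, under $\mathbb P$,*
$$|\operatorname{Cov}(f,g)|\le e^{-\mu(r-1)}\sqrt{\operatorname{Var}f\,\operatorname{Var}g}.\tag{5.1}$$

*Proof.* Let $M\le L$. By Lemma 1(ii), $1-\widehat Z_{L,2M}/\widehat Z_{L,M}^2$ is the probability that two independent matchings of the split graph have a cycle component with odd vertical winding number. Such a cycle passes through $u^\circ$ and $v^\circ$ for some $u$ in row $0$ and some $v$ in row $M/2$.

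Fix $u$ and $v$, and delete the edges $u^\circ u'$ and $v^\circ v'$ from the matchings that contain them. This operation is injective and multiplies the weight by $(ab)^2\asymp z^4$. It produces a pair with $J_{uv}\ge1$. Therefore (3.2) and (4.1) give
$$1-\widehat Z_{L,2M}/\widehat Z_{L,M}^2\le CL^2z^{-2}e^{-cM/\xi}.$$
Apply this to the tori $L\times L$ and $2L\times L$. By (2.2) and (3.5),
$$\Delta(L)\le CL^2z^{-2}e^{-cL/\xi}+Cz^2L^2,$$
provided that the right-hand side is small.

Let $L$ be an even integer nearest to $K\xi\log(1/z)$, with $K$ a large absolute constant. The first term is then at most $z$, and the second is $O(z^{6/7}\log^2z)$. Hence $44\Delta(L)\le z^{1/2}$. Lemma 3 applies with the rate
$$\frac{\log(1/z)}{2L}\ge cz^{4/7}.$$
The two logarithms have cancelled, so the polynomial factors above have cost nothing.

On the infinite cylinder of circumference $L'=2^jL$, the sets of matching edges between successive rows form a stationary reversible Markov chain. Its transition matrix is conjugate to $T_{L'}/\lambda_0$. Given one of these sets, the matchings above and below it are independent. This proves (5.1) on the cylinder. The cylinder measures converge to the unique Gibbs measure $\mathbb P$. So (5.1) holds for local functions, and by density for all square-integrable ones. ∎

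The next theorem applies in particular to an Aztec rectangle with any prescribed holes. It shows that the boundary and the prescribed holes are felt only up to a distance of order $\xi\log(1/z)$.

**Theorem 12.** *Let $G$ be a finite induced subgraph of $\mathbb Z^2$ that contains all points within distance $R+1$ of a set $A$. The laws of the matching edges meeting $A$, in $G$ and under $\mathbb P$, differ in total variation by at most*
$$C|A|\,z^{-5}e^{-cz^{4/7}R}.$$
*The same holds for an even torus into which this neighbourhood embeds.*

*Proof.* Take independent matchings of $G$ and of a large torus $G'$. Suppose that no path of the symmetric difference leads from a vertex $v\in A$ to distance $R$ from $v$. Recolouring all components that meet $A$ preserves this event and the weight, and it exchanges the two configurations at $A$. So the total variation distance is at most the probability of the complementary event.

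Apply Lemma 2, let $G'$ grow, and use $|\Gamma(x)|\le e^{-\mu(|x|-1)}$ from Theorem 11. ∎

We now show that the exponent $4/7$ is exact.

**Theorem 13.** *For all $x\ne0$ and all odd $r\ge1$,*
$$|\Gamma(x)|\le Cz^2|x|^{-1/2}e^{-cz^{4/7}|x|},\qquad \Gamma((0,r))\ge cz^{16/7}e^{-Cz^{4/7}r}.\tag{5.2}$$
*In particular,*
$$cz^{4/7}\le m(z)\le Cz^{4/7}.$$

*Proof.* Let $0<|u-v|\le\xi$, and take an even torus of side $L\approx K\xi\log(1/z)$. For large $K$, Theorem 12 shows that the laws of $(n_u,n_v)$ on this torus and in the plane differ by at most $z^{10}$.

Since $\theta L=O(z^{3/7}\log(1/z))$, Theorem 6 shows that $|\Phi|\le z^{1/3}$ except with probability $z^{10}$. By (4.1), $\langle|h_u|\rangle\le Cz$ and $\langle|h_uh_v|\rangle\le Cz^2$. Hence (3.1) and the symmetry $\sigma\to-\sigma$ give
$$\rho=\langle d_u\rangle+O(z^{4/3}),$$
$$\Gamma(v-u)=\langle d_ud_v\rangle-\langle d_u\rangle\langle d_v\rangle-\varepsilon_u\varepsilon_v\,y^2\cos^2\theta\,\langle Y_uY_v\rangle+O(z^{7/3}).$$
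Now use (3.2) and Theorem 10. As $4/3>8/7$ and $z^{1/3}\le\xi^{-1/2}$, we obtain
$$cz^{8/7}\le\rho\le Cz,\qquad|\Gamma(x)|\le Cz^2|x|^{-1/2}\quad\text{for }0<|x|\le\xi.\tag{5.3}$$

Consider again the Markov chain on the cylinder, with transition operator $\mathcal P$. Let $\phi_j$ be the conditional mean of $n_{(j,0)}$, centred, given the edges between rows $0$ and $1$. By reflection symmetry, the covariance of $n_{(0,0)}$ and $n_{(j,r)}$ is $(\phi_0,\mathcal P^{r-1}\phi_j)$. By translation symmetry, all $\phi_j$ have the same spectral measure. Passing to a limit, we obtain a positive measure $\nu$ on $[-e^{-\mu},e^{-\mu}]$ such that
$$|\Gamma(x)|\le F(|x|),\qquad\text{where }F(r)=\int|\lambda|^{r-1}d\nu(\lambda),$$
and $F(r)=\Gamma((0,r))$ for odd $r$.

The function $F$ is log-convex, and $F(r+1)\le e^{-\mu}F(r)$. Together with (5.3) this gives
$$F(r)\le Cz^2r^{-1/2}e^{-cr/\xi},\tag{5.4}$$
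which is the first half of (5.2).

The sum rule of Lemma 1(i) passes from large tori to the plane, since Lemma 2 with $G=G'$ controls the tails. Thus
$$\rho(1-\rho)=\sum_{x\ne0}|\Gamma(x)|\le\sum_{r\ge1}8rF(r).\tag{5.5}$$
By (5.3) and (5.4), both sides have order $z^{8/7}=z^2\xi^{3/2}$.

For a small absolute constant $\eta$, (5.4) shows that the terms with $r\notin[\eta\xi,\xi/\eta]$ contribute at most half of $\rho(1-\rho)$. Since $F$ decreases, it follows that $F(\eta\xi)\ge cz^2\xi^{-1/2}=cz^{16/7}$. On the other hand, $F(\eta\xi/2)\le Cz^{16/7}$. Log-convexity gives the second half of (5.2) for $r\ge\eta\xi$, and monotonicity gives it for smaller $r$. ∎

Our last result identifies the scaling limit. It needs one more quoted theorem, on which the preceding results do not depend. For a set $H$ of $p$ black and $p$ white vertices, let
$$\operatorname{Mon}(H)=\lim_{N\to\infty}\operatorname{pm}(G_N\setminus H)/\operatorname{pm}(G_N),$$
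where the finite graphs $G_N$ exhaust the lattice as in [9]. Dubédat [9, Section 8] proved that there are constants $c_p>0$ with
$$\operatorname{Mon}(H)\sim c_p\prod_{\{u,v\}\subseteq H}\|u-v\|^{\varepsilon_u\varepsilon_v/2}\tag{5.6}$$
as the Euclidean distances $\|u-v\|$ tend to infinity with bounded ratios.

Put $\chi(x)=\min(1,\|x\|^{-3})$. Let $\Pi_K$ be the neutral Coulomb gas in which $p$ charges $q_i=+1$ and $p$ charges $q_i=-1$, for any $p\ge0$, have the weight
$$\frac{(c_1/4)^p}{p!^2}\prod_{i<j}\|x_i-x_j\|^{q_iq_j/2}\prod_{i=1}^{2p}\chi(x_i/K)\,dx_i.\tag{5.7}$$

**Theorem 14.** *As $K\to\infty$, the gas $\Pi_K$ converges in law to a charged point process $\Pi$ of positive finite intensity, which is invariant under all Euclidean motions. Under $\mathbb P$, the holes, marked by their colours and scaled by $z^{4/7}$, converge in law to $\Pi$ as $z\to0$. If $f$ and $g$ depend on $\Pi$ in two half-planes at distance $r$, then*
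$$|\operatorname{Cov}(f,g)|\le e^{-cr}\sqrt{\operatorname{Var}f\,\operatorname{Var}g}.$$

*Proof.* Let $H=\{b_1,\dots,b_p,w_1,\dots,w_p\}$. Superimpose two matchings and recolour the path that starts at $b_1$. This gives
$$\operatorname{Mon}(H)\le\sum_{j}\operatorname{Mon}(b_1,w_j)\operatorname{Mon}(H\setminus\{b_1,w_j\}),\tag{5.8}$$
$$\operatorname{Mon}(b_1,w_1)\operatorname{Mon}(H\setminus\{b_1,w_1\})\le\operatorname{Mon}(H)+\sum_{j\ge2}\operatorname{Mon}(b_j,w_1)\operatorname{Mon}(H\setminus\{b_j,w_1\}).$$
Insert (5.6), pass to the scaling limit, and then let $w_1$ approach $b_1$. The terms with $j\ge2$ stay bounded. Comparing the singular terms gives $c_p=c_1c_{p-1}$, so $c_p=c_1^p$.

Let $R=\lceil1/z\rceil$. Give $G_N$ the weights $z_x=z\chi(x/(K\xi))$ for $|x|\le3R$, and $z_x=0$ elsewhere. As $N\to\infty$, the law of its holes tends to the law proportional to $\operatorname{Mon}(H)\prod_{x\in H}z_x$. Call the rescaled process $\Pi_{z,K}$.

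By (5.8), $\operatorname{Mon}(H)$ is at most the permanent of the matrix $(C\|b_i-w_j\|^{-1/2})$. Since $z^2\xi^{7/2}=1$, this gives an integrable majorant for the rescaled weights, of total mass at most $C(K)^p/p!$. By dominated convergence, (5.7) has finite mass and $\Pi_{z,K}\to\Pi_K$ as $z\to0$.

We now compare $\Pi_{z,K}$ with $\mathbb P$ in a window $A=\{|v|\le\alpha\xi\}$, where $\alpha$ is fixed and $K$ is much larger. Take independent matchings of $G=G_N$ and of a large torus $G'$ with constant weight $z$. Call $v\in A$ *bad* if it is an end of a component that reaches distance $R$ from $v$, or whose other end $x$ has $\|x\|>K\xi$.

By Lemma 2 with $\zeta=z^4$, the first possibility has probability at most $z^{10}$. A given path $\gamma$ from $v$ to $x$ is a component with probability at most $2z^2w_\gamma w'_\gamma$. By the Cauchy–Schwarz inequality and (2.1), in the limit of large $G'$,
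$$\Pr(v\text{ bad})\le z^{10}+2\,(\mathbb E_Gn_v)^{1/2}\Big(\sum_{\|x\|>K\xi}\frac{|\Gamma(x-v)|}{\chi(x/(K\xi))}\Big)^{1/2}.$$
By (5.2) the last sum is at most $\epsilon_Kz^{8/7}$, where $\epsilon_K\to0$ as $K\to\infty$, uniformly in $z$.

If $v$ is not bad, recolouring the component that ends at $v$ preserves the weight. Hence $\mathbb E_Gn_v\le\rho+\Pr(v\text{ bad})$. Since $\rho\le Cz^{8/7}$ by (5.5), the two inequalities give $\mathbb E_Gn_v\le Cz^{8/7}$. They then give
$$\Pr(v\text{ bad})\le C\epsilon_K^{1/2}z^{8/7}+z^{10}.$$
If no vertex of $A$ is bad, we can recolour all components with an end in $A$. This exchanges the two sets of holes in $A$. As $|A|\le C\alpha^2z^{-8/7}$, their laws differ in total variation by at most $C\alpha^2\epsilon_K^{1/2}+o(1)$ as $z\to0$.

This bound, together with $\Pi_{z,K}\to\Pi_K$, shows that both limits in the theorem exist and are equal. The limit inherits invariance under rotations and reflections from (5.7), and invariance under translations from the lattice. By (5.5), the number of holes in a square of side $\xi$ has mean of order $1$ and bounded variance. So the intensity of $\Pi$ is positive and finite.

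Finally, (5.1) passes to the limit for bounded continuous local functions. It extends to all square-integrable functions by density, and to all directions by rotation. ∎

A change of scale in (5.7) alters the activity $c_1/4$ by an arbitrary factor. The Coulomb gas with pair weights $r^{\pm1/2}$ is therefore screened at every activity. Our argument does not show that $z^{-4/7}m(z)$ has a limit.
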